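\documentclass{siamltex}
\usepackage{amsmath,amssymb}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}

\title{Anomalous Shock Speeds and Long-Time Large Deviations for a Perturbed Scalar Conservation Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a viscous conservation law on the line with a Lipschitz flux $F$, convex or not, and an additive random force of strength $\eps$. We prove a full large deviation principle on the space-time scale $T$ when $T\to\infty$ and $\eps^{4/3}\log T\to s<\infty$. For $s>0$ the rate function is in general not the one suggested by Freidlin--Wentzell theory. It belongs to an inviscid conservation law with a renormalized flux $F_s$, which solves $\partial_sF_s=\alpha(F_s'')^{1/3}$ with a universal constant $\alpha$. Consequently a shock does not in general keep its Rankine--Hugoniot speed, and we obtain the exact exponential rate of its displacement from the new trajectory. For nonconvex fluxes the noise can split an admissible shock or remove the nonlinearity altogether. For a convex flux and any fixed noise strength, we show that all shocks have the same limiting speed, whatever their end states.
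\end{abstract}

\section{Introduction}

Shock profiles are very stable, and one expects a weak random force to do no more than shake a shock about its Rankine--Hugoniot trajectory. Garnier, Papanicolaou and Yang \cite{GPY} accordingly treat a displacement as a rare event. They consider a viscous conservation law with a Lipschitz flux $F$ and a nearly white force of strength $\eps$. They prove a large deviation principle (LDP) on a fixed time interval, and they find the order of the rate for a displacement $x_0$ at time $T$ in several regimes. The case where $x_0$ and $T$ are both large is left open. Here we let $T\to\infty$ together with $\eps\to0$ and identify the exact rate. The answer contradicts the expectation above. If $\eps^{4/3}\log T\to s$, then both the typical behavior and the large deviations on the scale $T$ are governed by a different flux $F_s$, defined by
\begin{equation}\label{eq:flow}
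\partial_sF_s=\alpha\,(\partial_u^2F_s)^{1/3},\qquad F_0=F .
\end{equation}
The cube root is the real one, and $\alpha>0$ does not depend on the flux, the viscosity or the correlation of the noise. This is our main result, Theorem \ref{thm:main}. It implies that a displacement proportional to $T$ becomes the typical event at times $\exp(s\eps^{-4/3})$. This is long before the times $\exp(c\eps^{-2})$ at which one would expect rare events to occur.

Earlier large deviation results for conservation laws concern a fixed viscosity \cite{CW,GPY}, a spatially regular force \cite{DWZZ}, or a conservative noise that is small compared with the viscosity \cite{Mariani}. The flux is not renormalized in any of them. The scale $\exp(\eps^{-4/3})$ is known from the planar random field Ising model \cite{DW} and is related to the matching theorem of \cite{LS}. The closest earlier work concerns curves that minimize a Dirichlet energy in a Brownian potential, which is a discrete form of the forced inviscid Burgers equation. Otto, Palmieri and Wagner \cite{OPW} proved that the minimal energy per unit length diverges logarithmically, and $\alpha$ is their constant. See \cite{OP} for an optimal error bound and \cite{DEP} for tail estimates. Cheng, Otto and Palmieri \cite{COP} use this model to analyze a planar isoperimetric problem. All of these are minimization problems. A conservation law with a nonconvex flux is not one, and the corresponding Hamilton--Jacobi equation has no subadditive action. Homogenization of nonconvex equations can fail even in a stationary medium \cite{Z}, and positive results such as \cite{ATY,DSZ} do not cover a noise that acts equally on all scales.

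Our proof uses the comparison principle in place of minimization. We attach an effective flux to each scale. If a parabola lies below it near one point, we use the model of \cite{OPW} to build a barrier across about $\eps^{-2/5}$ dyadic scales. This range is long enough for the effect of the noise to dominate the errors, and short enough for the slope of the barrier to stay near that point. The effective fluxes therefore form a monotone and consistent scheme for (\ref{eq:flow}), in the spirit of \cite{BS}. We also borrow the error analysis of monotone schemes from \cite{CL} and the isoperimetric approach to Gaussian large deviations from \cite{Ledoux}. Concentration replaces subadditivity in \cite{DSZ} as well, and a nonlinearity that evolves with the logarithm of the scale appears in \cite{DG} for a different equation.

Section \ref{sec:model} sets up the equation. Section \ref{sec:LDP} states the LDP, and Section \ref{sec:shock} applies it to shocks. Section \ref{sec:ren} contains the central argument, the renormalization of the flux, and Section \ref{sec:proof} deduces the LDP from it. Open problems are listed in Section \ref{sec:end}. The more technical proofs are in the appendices.

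\section{The perturbed conservation law}\label{sec:model}

Let $\xi$ be a space-time white noise. We consider
\begin{equation}\label{eq:u}
u_t+(F(u))_x=Du_{xx}+\eps\,\phi_0(x/T)\,(\phi_1*\xi)(t,x),\qquad x\in\RR,\quad t\in[0,T],
\end{equation}
where the convolution acts in $x$.

\begin{assumption}\label{ass}
The flux $F$ is Lipschitz with constant $C_F$, and $D>0$. The function $\phi_0\ge0$ is bounded and Lipschitz. The finite signed measure $\phi_1$ has total mass one, and $\int|x|\,|\phi_1|(dx)<\infty$.
\end{assumption}

The noise has the form used in \cite{GPY}, with a window proportional to $T$. The choice $\phi_0\equiv1$, $\phi_1=\delta_0$ gives space-time white noise.

We work with a primitive of $u$. For $\lambda\ge1$ let $\phi_1^\lambda$ be the image of $\phi_1$ under $x\mapsto x/\lambda$. For a bounded function $a$, the equation \emph{at scale $\lambda$ with amplitude $a$} is
\begin{equation}\label{eq:h}
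h_t+F(h_x)=\frac D\lambda h_{xx}+\dot B,\qquad
B(t,x)=\int_0^t\!\!\int_0^x a(y)(\phi_1^\lambda*\xi)(r,y)\,dy\,dr .
\end{equation}
The field $k\xi(kt,kx)$ is again a white noise. Hence $k^{-1}h(kt,kx)$ solves the equation at scale $k\lambda$ with amplitude $a(k\,\cdot)$. In particular $u(Tt,Tx)=h^\eps_x(t,x)$, where $h^\eps$ solves (\ref{eq:h}) at scale $T$ with amplitude $\eps\phi_0$. Moving the base point $0$ of the $y$-integral adds the same function of time to $B$ and to $h$, so it does not affect $h-B$.

Solutions are mild solutions. The stochastic convolution and its $x$-derivative are continuous and grow at most polynomially. Since $F$ is Lipschitz, Picard iteration gives a unique pathwise solution, simultaneously for all initial data whose derivative grows at most polynomially. The same is true if we add to the right side of (\ref{eq:h}) a source $\Phi$ that has polynomial growth or is the primitive in $x$ of an $L^2$ function.

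Constants $C,c$ may depend on $C_F,D,\phi_0,\phi_1$, but not on $\eps$ or $\lambda$, nor otherwise on $F$. We write $L=\log(1/\eps)$. An event has \emph{high probability} if its probability tends to one as $\eps\to0$, with the same uniformity.

The variance of $\iint k\,(\phi_1^\lambda*\xi)$ is at most $C\|k\|_{L^2}^2$. We use two standard Gaussian estimates \cite{Ledoux}.
\begin{itemize}
\item[(G1)] Let $Z$ be a centered Gaussian field on a unit interval or square, with $\EE Z(z)^2\le\rho^2$ and $\EE|Z(z)-Z(z')|^2\le\rho^2\Lambda|z-z'|^{1/2}$, where $\Lambda\ge2$. Then $\PP\big(\sup|Z|>C\rho(\sqrt{\log\Lambda}+r)\big)\le e^{-r^2}$.
\item[(G2)] If $\PP(\xi\in A)\ge1/2$, then outside an event of probability $e^{-r^2/2}$ we have $\xi\in A+f$ for some $f$ with $\|f\|_{L^2}\le r$. In particular, a functional that is $\rho$-Lipschitz under $L^2$ shifts of $\xi$ has Gaussian tails of width $C\rho$ about its median and about its mean.
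\end{itemize}

The next three lemmas compare solutions. They are proved in Appendix \ref{app:A}.

\begin{lemma}\label{lem:FK}
Let $h$ and $\tilde h$ solve (\ref{eq:h}) on $[t_0,t]$ with the same noise and with sources whose difference is $\Phi$. For each $x$ there is a diffusion $X$, run backward from $X_t=x$, with drift bounded by $C_F$ and variance $2D/\lambda$ per unit time, such that
\[
(h-\tilde h)(t,x)=\mathbf E\Big[(h-\tilde h)(t_0,X_{t_0})+\int_{t_0}^t\Phi(r,X_r)\,dr\Big].
\]
Here $\mathbf E$ averages over $X$ with $\xi$ frozen.
\end{lemma}

\begin{lemma}\label{lem:shift}
Let $a=\eps\phi_0$, and let $h[f]$ be the solution when $\xi$ is replaced by $\xi+f/\eps$. For each $R$ there is a compact set $\mathcal K_R\subset L^2([0,1]\times\RR)$, independent of $\eps$, $\lambda$, $\xi$ and the initial datum, and depending on $F$ only through $C_F$, such that
\[
\sup_{[0,1]\times[-R,R]}\big|h[f]-h[f']\big|\le|f-f'|_R:=\sup_{k\in\mathcal K_R}|\langle f-f',k\rangle| .
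\]
\end{lemma}

\begin{lemma}\label{lem:crude}
Let $h$ and $\tilde h$ solve (\ref{eq:h}) with the same datum and source, and with amplitudes such that $|a(x)-\tilde a(x)|\le\delta(1+|x|)$. There is a random variable $K$, the same for all data and sources, such that $\PP(K>C+Cr)\le e^{-r^2}$ and
\[
|h-\tilde h|+|B-\tilde B|\le\delta(1+\log\lambda)K\quad\text{on }[0,1]^2 .
\]
\end{lemma}

\section{Large deviation principle}\label{sec:LDP}

We first define $\alpha$. Let $W_1,W_2,\dots$ be independent standard two-sided Brownian motions. For $N$ a power of two, set
\begin{equation}\label{eq:A}
A_N(y,x)=\min\Big\{\frac12\sum_{j=1}^N(x_j-x_{j-1})^2+\sum_{j=1}^{N-1}W_j(x_j):\ x_0=y,\ x_N=x\Big\}.
\end{equation}
We use three known facts about this model.
\begin{itemize}
\item[(K1)] $\EE A_N(0,0)/(N\log N)\to-\alpha$ for some $\alpha\in(0,\infty)$ \cite[Theorem 2]{OPW}.
\item[(K2)] Let $y$ and $x$ range over two given intervals of length $N$. The supremum of $|x_{N/2}-(x+y)/2|$ over all the corresponding minimizers exceeds $rN$ with probability at most $Ce^{-cr^3}$ \cite[Corollary 3]{OPW}.
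\item[(K3)] $\PP(|A_N(0,0)-\EE A_N(0,0)|>rN)\le Ce^{-cr^{3/2}}$ for $N\ge4$ \cite[Theorem 1.2]{DEP}.
\end{itemize}

Equation (\ref{eq:flow}) moves the graph of $F$ by the affine curvature flow \cite{AGLM,AST}. It has a unique uniformly continuous viscosity solution $F_s$, and the comparison principle holds in this class \cite{CIL,GGIS}.

\begin{lemma}\label{lem:flow}
\begin{enumerate}
\item $F_s$ is $C_F$-Lipschitz, and $\|F_s-F_{s'}\|_\infty\le C|s-s'|^{3/4}$.
\item For $s_0,\delta>0$ there is a function $\Psi(s,p)$ on $[0,s_0]\times\RR$ with
\[
|\Psi_p|\le C_F,\qquad|\Psi(s,\cdot)-F_s|\le C\delta(1+s),\qquad|\partial_s\Psi-\alpha\Psi_{pp}^{1/3}|\le C\delta,
\]
such that $\Psi_{pp}$, $\Psi_{ppp}$ and $\partial_s^2\Psi$ are bounded in terms of $s_0,\delta,C_F$.
\item If $F''$ is bounded and uniformly continuous, then $F_s=F+\alpha s(F'')^{1/3}+o(s)$ uniformly as $s\to0$.
\item If $F$ is periodic, then $F_s$ is constant for all large $s$.
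\end{enumerate}
\end{lemma}
\begin{proof}
See Appendix \ref{app:flow}.
\end{proof}

Let $g_0$ be Lipschitz. The rate function is defined through the control problem
\begin{equation}\label{eq:control}
h_t+F_{s\phi_0(x)^{4/3}}(h_x)=\int_0^x\phi_0(y)f(t,y)\,dy,\qquad h(0,\cdot)=g_0 .
\end{equation}
For $f\in\mathcal C_c^\infty(\RR^2)$ the Hamiltonian is uniformly continuous in all its variables. Hence there is a unique uniformly continuous viscosity solution $\cH_s[f]$ \cite{Ishii}. We show in Section \ref{sec:proof} that $\cH_s$ extends continuously to $L^2([0,1]\times\RR)$. The space $\mathcal C([0,1]\times\RR)$ carries the topology of locally uniform convergence.

\begin{theorem}\label{thm:main}
Let Assumption \ref{ass} hold, and let $T=T(\eps)$ satisfy
\begin{equation}\label{eq:regime}
T\to\infty,\qquad\eps^{4/3}\log T\to s\in[0,\infty).
\end{equation}
Suppose that the deterministic data $h^\eps(0,\cdot)$ are equi-Lipschitz and converge locally uniformly to $g_0$. Then $h^\eps$ satisfies the LDP in $\mathcal C([0,1]\times\RR)$ with speed $\eps^{-2}$ and good rate function
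\[
I_s(h)=\inf\Big\{\frac12\int_0^1\|f(t,\cdot)\|_{L^2}^2\,dt:\ h=\cH_s[f]\Big\}.
\]
In particular $h^\eps\to\cH_s[0]$ in probability. The same holds jointly for finitely many initial data driven by one noise, with one control $f$ for all of them.
\end{theorem}
\begin{proof}
See Sections \ref{sec:ren} and \ref{sec:proof}.
\end{proof}

\textbf{Remark.} For $\phi_0\equiv1$ it follows that $u(Tt,Tx)$ converges, as a distribution, to the entropy solution of $u_t+(F_s(u))_x=0$. The convergence is only weak in general. Indeed, for the constant datum $p$ we have $u\to p$, while (\ref{eq:h}) gives $F(u)\to F_s(p)$. When $\phi_0$ varies, the limiting flux depends on $x$. A force with mean zero then creates macroscopic waves out of a constant state.

\textbf{Remark.} The form of (\ref{eq:flow}) can be guessed from symmetry. Area-preserving linear maps of the $(t,x)$ plane preserve white noise and act on the curve $(u,F(u))$. The affine flow is the local, order-preserving evolution that commutes with them \cite{AGLM}. The proof does not use this observation.

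\section{Wave displacement over long times}\label{sec:shock}

In this section $\phi_0\equiv1$ and $u_->u_+$. Let $u$ solve (\ref{eq:u}) with a datum $U$ such that $u_+\le U\le u_-$ and
\[
\int_{-\infty}^0(u_--U)\,dx=\int_0^\infty(U-u_+)\,dx<\infty .
\]
A centered viscous Lax shock profile is an example. The noise also acts on the two end states, so we let $u^\pm$ be the solutions with constant data $u_\pm$ and the same noise. As Dunlap and Ryzhik \cite{DR} do for Burgers' equation, we define the center $\mathcal C(t)$ of the wave by the equal area rule
\begin{equation}\label{eq:center}
\int_{-\infty}^{\mathcal C(t)}(u^--u)(t,x)\,dx=\int_{\mathcal C(t)}^\infty(u-u^+)(t,x)\,dx .
\end{equation}
Appendix \ref{app:shock} shows that this determines a unique point. Without noise $\mathcal C(t)=\gamma t$, where $\gamma$ is the Rankine--Hugoniot speed of $F$. Let $\cH_s^\pm$ be the solution maps of (\ref{eq:control}) for $g_0(x)=u_\pm x$.

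\begin{theorem}\label{thm:shock}
Under (\ref{eq:regime}), $\mathcal C(T)/T$ satisfies the LDP with speed $\eps^{-2}$ and good rate function
\[
\mathcal J_s(v)=\inf\Big\{\tfrac12\|f\|_{L^2}^2:\ \cH_s^+[f](1,0)-\cH_s^-[f](1,0)=(u_--u_+)v\Big\}.
\]
The only zero of $\mathcal J_s$ is
\[
\gamma_s=\frac{F_s(u_-)-F_s(u_+)}{u_--u_+}.
\]
If $F_s$ is differentiable at $u_\pm$ and $F_s'(u_-)\ne F_s'(u_+)$, then
\begin{equation}\label{eq:quad}
\mathcal J_s(v)=\frac{(u_--u_+)^2(v-\gamma_s)^2}{|F_s'(u_-)-F_s'(u_+)|}\,(1+o(1))\qquad\text{as }v\to\gamma_s .
\end{equation}
\end{theorem}
\begin{proof}
See Appendix \ref{app:shock}.
\end{proof}

For $F$ as in part 3 of Lemma \ref{lem:flow},
\[
\gamma_s=\gamma+\alpha s\,\frac{F''(u_-)^{1/3}-F''(u_+)^{1/3}}{u_--u_+}+o(s).
\]
Thus the speed changes whenever the curvatures at the end states differ. For small $s>0$ it is then the Rankine--Hugoniot trajectory that has exponentially small probability.

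\textbf{Remark.} Two further effects are specific to nonconvex fluxes. First, if $F$ is periodic, part 4 of Lemma \ref{lem:flow} shows that the limiting equation is $u_t=0$ for large $s$. No wave breaks on the scale $T$. Second, an admissible shock can split. Take $u_\mp=\pm1$ and a flux with bounded derivatives such that $F<0$ on $(-1,1)$, $F(\pm1)=0$, $F''(\pm1)=-1$, $F(0)=-\kappa$ and $F''(0)=0$. Keep the bounds on the derivatives fixed, let $\kappa$ be small, and set $s=2\kappa/\alpha$. Then $F_s(\pm1)=-2\kappa+o(\kappa)<F_s(0)$. The Oleinik condition holds for $F$ and fails for $F_s$, so the limit is no longer a single shock.

Our estimates are uniform in the flux, so they also apply to noise that is not small.

\begin{theorem}\label{thm:fixed}
Let $F$ be convex and Lipschitz, with $c_\pm=\lim_{u\to\pm\infty}F(u)/u$. For every fixed $\eps>0$ and all $u_->u_+$,
\[
\frac{\mathcal C(T)}T\to\frac{c_-+c_+}2\quad\text{in probability as }T\to\infty .
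\]
\end{theorem}
\begin{proof}
See Appendix \ref{app:fixed}.
\end{proof}

In \cite{GPY} a general flux is made Lipschitz by modifying it for large $|u|$. Theorem \ref{thm:fixed} shows that over long times such a modification can determine the speed.

\section{Renormalization of the flux}\label{sec:ren}

\subsection{The effective flux and the result}

Let the amplitude $a$ be constant. For the solution of (\ref{eq:h}) with datum $g$, set $\hat S_\lambda g=h(1,\cdot)-B(1,\cdot)$. The law of the random operator $\hat S_\lambda$ is invariant under translations in $x$. With $\ell_p(x)=px$, we define the effective flux at scale $\lambda$ by
\[
H^a_\lambda(p)=-\EE\max_{0\le x\le1}\big[\hat S_\lambda\ell_p(x)-px\big],\qquad H_\lambda=H_\lambda^\eps .
\]
We record three properties. First, Lemma \ref{lem:crude} with $\tilde a=0$ gives
\begin{equation}\label{eq:base}
\|H_\lambda-F\|_\infty\le C\eps(1+\log\lambda).
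\end{equation}
Second, the maximum above is $C$-Lipschitz in $p$ by Lemma \ref{lem:FK}, and $Ca$-Lipschitz in $\xi$ by Lemma \ref{lem:shift}. Let $\cI$ be a compact interval and $0\le a\le C\eps$. Applying (G2) on an $\eps$-net of $\cI$, we get
\begin{equation}\label{eq:tail}
\PP\Big(\max_{p\in\cI,\ 0\le x\le1}\big[\hat S_\lambda\ell_p(x)-px+H^a_\lambda(p)\big]>C\eps(1+r)\Big)\le\Big(2+\frac{|\cI|}\eps\Big)e^{-r^2}.
\end{equation}
Third, let $\tilde F(z)=F(p+z)-c_0-c_1z$ with $|c_1|\le C_F$. Up to a centered Gaussian function of time, $h(t,x+c_1t)-p(x+c_1t)+c_0t$ solves (\ref{eq:h}) with flux $\tilde F$ and white noise $\xi(t,x+c_1t)$. The two terms $B(1,\cdot)$ have expected maximum $O(\eps)$ on bounded intervals. Therefore the effective flux of $\tilde F$ satisfies
\begin{equation}\label{eq:galileo}
|\tilde H_\lambda(z)-H_\lambda(p+z)+c_0+c_1z|\le C\eps .
\end{equation}

\begin{theorem}\label{thm:ren}
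For each $s_0$, as $\eps\to0$,
\[
H_\lambda(p)\ge F_{\eps^{4/3}\log\lambda}(p)-o(1),
\]
uniformly over $p\in\RR$, over $1\le\lambda\le\exp(s_0\eps^{-4/3})$ and over $C_F$-Lipschitz fluxes.
\end{theorem}

One inequality is enough. The function $-h$ solves (\ref{eq:h}) with flux $-F(-\,\cdot)$ and noise $-\xi$, and this reflection commutes with (\ref{eq:flow}). So every upper bound on solutions gives the matching lower bound. For example, by (\ref{eq:tail}) the solution with datum $\ell_p$ satisfies
\begin{equation}\label{eq:affine}
h(1,0)+F_{\eps^{4/3}\log\lambda}(p)\to0\quad\text{in probability,}
\end{equation}
with the same uniformity. Theorem \ref{thm:ren} is proved in the next three subsections.

\subsection{Comparison with inviscid solutions}

In this subsection we consider (\ref{eq:h}) at scale $\lambda/\tau$, where $\lambda\ge1$ and $\tau\le1$. The amplitude may vary, with $\|a\|_\infty\le C\eps$, and a source is allowed. Let $t_i=i\tau$, let $S_i$ be the solution operator from $t_{i-1}$ to $t_i$, and let $B_i=B(t_i,\cdot)-B(t_{i-1},\cdot)$. For a sequence $x_0,\dots,x_j$ set $\cE=\sum_i|x_i-x_{i-1}|^2/\tau$.

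\begin{lemma}\label{lem:iter}
Let $g_i$ be Lipschitz functions with $S_ig_{i-1}\le g_i+\beta_i$, and let $h$ be a solution with $h(0,\cdot)\le g_0$. Then for every $\mu>0$,
\[
h(t_j,x)\le g_j(x)+C\mu t_j+\sup\Big\{\sum_{i=1}^j\beta_i(x_i)-\mu\cE:\ x_j=x\Big\}.
\]
\end{lemma}
\begin{proof}
Over one step, the diffusion of Lemma \ref{lem:FK} has mean square displacement at most $C\tau^2$. Hence $d_i=h(t_i,\cdot)-g_i$ satisfies
\[
d_i(x)\le\beta_i(x)+\mathbf E\,d_{i-1}(X_{t_{i-1}})\le\beta_i(x)+C\mu\tau+\sup_y\big[d_{i-1}(y)-\mu|x-y|^2/\tau\big].
\]
The claim follows by iteration.
\end{proof}

Let $G(t,x,p)$ be continuous and let $\cI$ be a compact interval. We call a Lipschitz function $g$ on $[0,1]\times\RR$ an \emph{$r$-supersolution} if $g-(t^2+x^2)/(2r)$ is concave and, almost everywhere, $g_x\in\cI$ and $g_t+G(t,x,g_x)\ge0$. The next lemma turns information about affine data into information about all data.

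\begin{lemma}\label{lem:scheme}
Let $\tau=2^{-k}\ge\eps^2$. On an event of high probability, depending only on $B$, the following holds for all $G,\cI,\delta,r$. Suppose that
\begin{equation}\label{eq:cons}
S_i\ell_p(x)-B_i(x)\le px-\tau G(t_i,x,p)+\tau\delta(1+|x|)
\end{equation}
for all $i\le1/\tau$, $x\in\RR$ and $p\in\cI$. If $g$ is an $r$-supersolution and $h$ is a solution with $h(0,\cdot)\le g(0,\cdot)$, then
\[
h(t_j,x)\le g(t_j,x)+C\tau/r+C(\delta+\eps L^2)(1+x^2),\qquad j\le1/\tau .
\]
\end{lemma}

\begin{lemma}\label{lem:infconv}
Let $\bar h$ be a uniformly continuous viscosity solution of $\bar h_t+G(t,x,\bar h_x)=0$ on $[0,2]\times\RR$.
\begin{enumerate}
\item If $G$ is uniformly continuous and $\omega>0$, then for some $r$ and $\cI$ there is an $r$-supersolution with $\bar h\le g\le\bar h+\omega$.
\item Suppose that $G=G(p)$, that $\bar h$ is $1$-Lipschitz in each variable, and that $\bar h_x\in\cI$. Then for each $r\le c$ there is an $r$-supersolution with $\bar h\le g\le\bar h+Cr$.
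\end{enumerate}
\end{lemma}

Both lemmas are proved in Appendix \ref{app:C}.

\subsection{One range of scales}

Let $a=\eps$. For the rest of Section \ref{sec:ren} we set
\[
\tau=2^{-k}\in[\eps^2,2\eps^2),\qquad n=\lfloor\eps^{-2/5}\rfloor,\qquad N=2^n,\qquad\sigma=\eps^{4/3}\log(N/\tau).
\]
Then $\sigma\sim\eps^{4/3}\log N\sim\eps^{14/15}\log2$. The choice of $n$ ensures both
\[
\eps L^2=o(\sigma)\qquad\text{and}\qquad\eps^{2/3}n^{4/3}\le\eps^{2/15}.
\]
Fix $\eta\in(0,1)$ and let $\eta\le|q|\le1/\eta$. In this subsection, constants and $o(\cdot)$ terms may depend on $\eta$ but not on $q$. The time-one solution operator of $h_t+\frac q2h_x^2=0$ is
\[
\cQ g(x)=\min_y\Big[g(y)+\frac{(x-y)^2}{2q}\Big]\qquad\text{if }q>0,
\]
with a maximum in place of the minimum if $q<0$.

\begin{lemma}\label{lem:burgers}
Let $W_i$ be independent standard two-sided Brownian motions. With high probability there are $\eta$-Lipschitz functions $g_0=0,g_1,\dots,g_N$ on $\RR$ such that
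\begin{align}
\cQ g_{i-1}(x)+\eps W_i(x)&\le g_i(x)+C\eps+Cx^2/N^3,\qquad x\in\RR,\quad1\le i\le N,\label{eq:b1}\\
\max_{0\le x\le N}g_N(x)&\le-N\sigma\,(\alpha q^{1/3}-o(1)).\label{eq:b2}
\end{align}
\end{lemma}
\begin{proof}
See Appendix \ref{app:burgers}.
\end{proof}

The following proposition is the key step. Its hypothesis is local in the slope, and $q$ may have either sign.

\begin{proposition}\label{prop:step}
Let $\lambda\ge1$, and suppose that $H_\lambda(z)\ge qz^2/2$ for $|z|\le\eta$. Then
\[
H_{\lambda N/\tau}(0)\ge\sigma\,(\alpha q^{1/3}-o(1)),
\]
uniformly in $\lambda$, $q$ and $F$.
\end{proposition}

\begin{proof}
We work at scale $\lambda/\tau$ and first treat one unit of time. Divide $[0,1]\times\RR$ into squares of side $\tau$. After magnification, the equation in each square is the equation at scale $\lambda$. There are at most $\eps^{-4}$ squares per unit area. By (\ref{eq:tail}) and a union bound, (\ref{eq:cons}) holds with high probability for $G(p)=qp^2/2$, $\cI=[-\eta,\eta]$ and $\delta=\eps L$.

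Now apply Lemma \ref{lem:scheme} and part 2 of Lemma \ref{lem:infconv} with $r=\eps$. With high probability we also have $|B(1,\cdot)|\le\eps L$ on $[0,1]$, and so
\[
\sup_g\ \max_{0\le x\le1}\big[\hat S_{\lambda/\tau}g(x)-\cQ g(x)\big]\le C\eps L^2 ,
\]
where $g$ runs over all $\eta$-Lipschitz functions. By Lemma \ref{lem:shift} the left side is $C\eps$-Lipschitz in $\xi$. By (G2) it exceeds $C\eps(L^2+r)$ with probability at most $e^{-r^2}$. By stationarity the same bound holds on every unit interval.

We next take $N$ steps of unit length. Let $S_i$ now be the solution operator from time $i-1$ to time $i$, and let $W_i(x)=\int_{i-1}^i\int_0^x\xi$. The field $B(i,\cdot)-B(i-1,\cdot)-\eps W_i$ has variance at most $C\eps^2$ at every point, because $\phi_1$ has mass one and a first moment. Its increments have variance at most $C\eps^2|x-y|$, so (G1) applies to it. It follows that the variables
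\[
Y_{i,j}=\sup_g\ \max_{j\le x\le j+1}\big[S_ig(x)-\cQ g(x)-\eps W_i(x)\big]
\]
satisfy $\EE\exp(Y_{i,j}/\eps)\le e^{CL^2}$. The rows $(Y_{i,j})_j$ are independent. Summing over all integer sequences $j_1,\dots,j_N$ with $0\le j_N\le N$ gives
\[
\EE\sum_{(j_i)}\exp\Big(\frac1\eps\sum_{i=1}^NY_{i,j_i}-\sum_{i=2}^N|j_i-j_{i-1}|\Big)\le(N+1)3^Ne^{CL^2N}.
\]
We use Markov's inequality and $|\lfloor x\rfloor-\lfloor y\rfloor|\le2+|x-y|^2$. With high probability, every real sequence with $0\le x_N\le N$ then satisfies
\begin{equation}\label{eq:greedy}
\sum_{i=1}^NY_{i,\lfloor x_i\rfloor}\le C\eps L^2N+\eps\cE,\qquad\cE=\sum_{i=1}^N|x_i-x_{i-1}|^2 .
\end{equation}

Take the functions $g_i$ of Lemma \ref{lem:burgers}. By (\ref{eq:b1}) and the definition of $Y_{i,j}$,
\[
S_ig_{i-1}(x)\le g_i(x)+Y_{i,\lfloor x\rfloor}+C\eps+Cx^2/N^3 .
\]
For the sequences above $x_i^2\le2N^2+2N\cE$. Hence $\sum_iCx_i^2/N^3\le C+\eps\cE$ for small $\eps$. Let $h$ be the solution with zero datum. We apply Lemma \ref{lem:iter} with unit steps and $\mu=2\eps$, and use (\ref{eq:greedy}). This gives
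\[
h(N,x)\le g_N(x)+C\eps L^2N,\qquad0\le x\le N .
\]
By (G1), $|B(N,\cdot)|\le\eps LN$ on $[0,N]$ with high probability. Together with (\ref{eq:b2}), this yields
\[
\frac1N\max_{0\le x\le N}\big[h(N,x)-B(N,x)\big]\le-\sigma(\alpha q^{1/3}-o(1))
\]
with high probability. By scaling, the left side has mean $-H_{\lambda N/\tau}(0)$. Its mean and its median differ by at most $C\eps=o(\sigma)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ren}}

Fix $\delta\in(0,1)$ and take $\Psi$ from Lemma \ref{lem:flow}. Choose $\eta\le\delta^3$ so small that $|\Psi_{pp}|+3\le1/\eta$ and $\eta|\Psi_{ppp}|\le\delta^3$. Write $\lambda=\lambda_m$, where $\lambda_j=\lambda_0(N/\tau)^j$ and $1\le\lambda_0<N/\tau$. We show by induction that, for small $\eps$,
\begin{equation}\label{eq:ind}
H_{\lambda_j}\ge\Psi(j\sigma,\cdot)-\kappa_j,\qquad\kappa_j=C_1\delta(1+j\sigma),\qquad0\le j\le m,
\end{equation}
with $C_1$ independent of $\delta$. For $j=0$ this follows from (\ref{eq:base}), since $\eps\log(N/\tau)\to0$.

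Assume (\ref{eq:ind}) for some $j<m$. Fix $p$, and evaluate $\Psi$ and its derivatives at $(j\sigma,p)$. One of the two numbers $\Psi_{pp}-\delta^3$ and $\Psi_{pp}-3\delta^3$ has modulus at least $\delta^3$. Call it $q$. Taylor's formula gives
\[
H_{\lambda_j}(p+z)\ge\Psi-\kappa_j+\Psi_pz+qz^2/2,\qquad|z|\le\eta .
\]
By (\ref{eq:galileo}), Proposition \ref{prop:step} applies to the $2C_F$-Lipschitz flux
\[
\tilde F(z)=F(p+z)-\Psi+\kappa_j+C\eps-\Psi_pz .
\]
Using (\ref{eq:galileo}) again and $\eps=o(\sigma)$, we obtain
\[
H_{\lambda_{j+1}}(p)\ge\Psi-\kappa_j+\sigma(\alpha q^{1/3}-o(1)).
\]
The cube root is H\"older continuous with exponent $1/3$, so $\alpha q^{1/3}\ge\partial_s\Psi-C\delta$. Since $\partial_s^2\Psi$ is bounded, the right side is at least $\Psi((j+1)\sigma,p)-\kappa_j-C\delta\sigma$ for small $\eps$. This proves (\ref{eq:ind}).

Finally $|m\sigma-\eps^{4/3}\log\lambda|\le\sigma$. Lemma \ref{lem:flow} therefore gives
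\[
H_\lambda\ge F_{\eps^{4/3}\log\lambda}-C\delta(1+s_0)-o(1),
\]
and $\delta$ is arbitrary.

\section{Proof of the large deviation principle}\label{sec:proof}

By Lemma \ref{lem:FK}, replacing $h^\eps(0,\cdot)$ by $g_0$ changes the solution by $o(1)$ on compact sets, uniformly in the noise. We make this replacement.

\subsection{Convergence under a smooth control}

\begin{proposition}\label{prop:LLN}
Under (\ref{eq:regime}), $h^\eps[f]\to\cH_s[f]$ in probability for every $f\in\mathcal C_c^\infty(\RR^2)$.
\end{proposition}

\begin{proof}
The shift adds to (\ref{eq:h}) the source $\int_0^x\phi_0\,(\phi_1^T*f)$. This converges uniformly to $\Phi=\int_0^x\phi_0f$, which is bounded and uniformly continuous. Set
\[
G(t,x,p)=F_{s\phi_0(x)^{4/3}}(p)-\Phi(t,x).
\]
Given $\omega>0$, let $g$, $r$ and $\cI$ be given by part 1 of Lemma \ref{lem:infconv} for $\bar h=\cH_s[f]$.

Choose $\tau=2^{-k}$ with $1\le\tau/\max(\eps,1/T)<2$, and set $\lambda=\tau T\ge1$. Either $\tau<2\eps$ or $\lambda<2$. Hence
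\begin{equation}\label{eq:tau}
\tau\to0,\qquad\eps^{4/3}\log\lambda\to s,\qquad\eps\tau(1+\log\lambda)=O(\eps^{2/3}).
\end{equation}
Magnify the square $[t_{i-1},t_i]\times[j\tau,(j+1)\tau]$ to unit size. We obtain the equation at scale $\lambda$, with an amplitude that differs from the constant $a_j=\eps\phi_0(j\tau)$ by at most $C\eps\tau|y|$. We estimate the solution with datum $\ell_p$, $p\in\cI$, in three steps.

First, by Lemma \ref{lem:FK} the source contributes $\Phi(t_i,j\tau)+o(1)$. Second, by Lemma \ref{lem:crude} and (\ref{eq:tau}), freezing the amplitude at $a_j$ changes $h-B$ by $O(\eps^{2/3})K$. Third, the frozen problem obeys (\ref{eq:tail}), and by Theorem \ref{thm:ren} and Lemma \ref{lem:flow},
\[
H_\lambda^{a_j}\ge F_{a_j^{4/3}\log\lambda}-o(1)\ge F_{s\phi_0(j\tau)^{4/3}}-o(1)
\]
uniformly in $j$. (For $a_j=0$ we have $H_\lambda^0=F$.) With high probability, in every square, $K\le L(1+|x|)$ and the maximum in (\ref{eq:tail}) is at most $\eps L(1+|x|)$. So (\ref{eq:cons}) holds with $\delta=o(1)$, and Lemma \ref{lem:scheme} gives
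\[
h^\eps[f](t_i,x)\le g(t_i,x)+o(1)(1+x^2)\qquad\text{for all }i\le1/\tau,\ x\in\RR .
\]

For $t_i\le t\le t_{i+1}$, compare $h^\eps[f]$ with the noiseless solution that has the same value at $t_i$. We apply Lemma \ref{lem:crude} with $\tilde a=0$ in each square. By (\ref{eq:tau}), the difference on compact sets is at most $O(\eps^{2/3}L)$ plus an increment of $B$, which accounts for the base point. Both tend to zero in probability. By Lemma \ref{lem:FK}, the noiseless solution is at most $\mathbf E\,h^\eps[f](t_i,X_{t_i})+O(\tau)$. Since $g$ is Lipschitz, we conclude that
\[
h^\eps[f]\le g+o(1)\le\cH_s[f]+\omega+o(1)
\]
on compact sets, with probability tending to one. The opposite bound follows by the reflection $h\mapsto-h$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Proposition \ref{prop:LLN}, the map $\cH_s$ inherits the bound of Lemma \ref{lem:shift} on smooth controls. It therefore extends to $L^2$ with the same bound. Since $\mathcal K_R$ is compact, weak convergence in $L^2$ implies convergence in $|\cdot|_R$. So $\cH_s$ is weakly continuous on balls, and the level set
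\[
\{I_s\le r^2/2\}=\{\cH_s[f]:\|f\|_{L^2}\le r\}
\]
is compact. Moreover, every $L^2$ ball is covered by finitely many arbitrarily small $|\cdot|_R$-balls with smooth centers. Let $d$ be a metric for locally uniform convergence. Proposition \ref{prop:LLN} and Lemma \ref{lem:shift} then give
\begin{equation}\label{eq:unif}
\sup_{\|f\|_{L^2}\le r}d\big(h^\eps[f],\cH_s[f]\big)\to0\quad\text{in probability.}
\end{equation}

For the upper bound, let $A$ be the set of noises for which this supremum is at most $\delta$. For small $\eps$ it has probability at least $1/2$. If $\xi\in A+f/\eps$ with $\|f\|_{L^2}\le r$, then $d(h^\eps,\cH_s[f])\le\delta$. By (G2),
\[
\PP\big(d(h^\eps,\{I_s\le r^2/2\})>\delta\big)\le e^{-r^2/(2\eps^2)} .
\]
Since the level sets are compact, this is the upper bound for closed sets.

For the lower bound, let $O$ be an open set containing $\cH_s[f]$. The Cameron--Martin formula reads
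\[
\PP(h^\eps\in O)=\EE\Big[1_{\{h^\eps[f]\in O\}}\exp\Big(-\frac{\langle\xi,f\rangle}\eps-\frac{\|f\|_{L^2}^2}{2\eps^2}\Big)\Big].
\]
By (\ref{eq:unif}), the event $\{h^\eps[f]\in O,\ \langle\xi,f\rangle\le0\}$ has probability at least $1/3$ for small $\eps$. Hence $\liminf\eps^2\log\PP(h^\eps\in O)\ge-\frac12\|f\|_{L^2}^2$.

Since (\ref{eq:unif}) holds simultaneously for finitely many initial data, the same argument gives the joint statement.

\section{Conclusion and open problems}\label{sec:end}

We have determined the large deviations of a randomly forced viscous conservation law, with an arbitrary Lipschitz flux, on long time scales up to $\exp(O(\eps^{-4/3}))$. The noise on the largest scale supplies the control in the rate function. The noise on the smaller scales changes the flux, and with it the speed and the admissibility of shocks.

Several questions are not settled here. Fluxes of superlinear growth, including the unsaturated Burgers flux, are not covered, because Lemma \ref{lem:FK} needs a bounded drift. The regime $\eps^{4/3}\log T\to\infty$ is reached only in Theorem \ref{thm:fixed}. We have not identified the one-point law of $u$, and we do not know the value of $\alpha$. For systems, such as those of gas dynamics that motivate \cite{GPY}, there is no comparison principle and a different method is needed.

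\appendix

\section{Proofs in Sections \ref{sec:model} and \ref{sec:LDP}}\label{app:A}

We write $\nu=D/\lambda$.

\subsection{Proof of Lemma \ref{lem:FK}}

The difference $d=h-\tilde h$ is a mild solution of
\[
d_t+bd_x=\nu d_{xx}+\Phi,\qquad b=\frac{F(h_x)-F(\tilde h_x)}{h_x-\tilde h_x},
\]
where $b=0$ if the denominator vanishes. Thus $|b|\le C_F$. Let $X$ be a Brownian motion of variance $2\nu$, run backward from $(t,x)$. Then $d(r,X_r)+\int_r^t(\Phi-bd_x)(r',X_{r'})\,dr'$ is a martingale in reversed time, with stochastic integrand $d_x$. Girsanov's theorem removes the term $bd_x$ and gives $X$ a drift of modulus $|b|$. All terms are integrable because of the polynomial growth.

\subsection{Proof of Lemma \ref{lem:shift}}

The two sources differ by $\int_0^x\phi_0\,\phi_1^\lambda*(f-f')$. By Lemma \ref{lem:FK}, the difference of the solutions at $(t,x)$ is $\langle f-f',k\rangle$, where
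\[
k=\check\phi_1^\lambda*(\phi_0\,\mathbf E\chi),\qquad\chi(r,y)=1_{\{0<r<t\}}\big(1_{\{y<X_r\}}-1_{\{y<0\}}\big),
\]
and $\check\phi_1^\lambda$ is the reflected measure. For $t\le1$ and $|x|\le R$ we have $\mathbf E\sup_rX_r^2\le C_R$ and $\mathbf E|X_r-X_{r'}|\le C|r-r'|^{1/2}$. So the functions $\mathbf E\chi$ are bounded in $L^2$, have uniformly small tails, and are equicontinuous under translations. These three properties are preserved by multiplication by $\phi_0$. They are also preserved by convolution with the measures $\check\phi_1^\lambda$, which are uniformly bounded and tight. The Riesz--Kolmogorov criterion gives the compact set.

\subsection{Proof of Lemma \ref{lem:crude}}

Let $P_\kappa=e^{\kappa\partial_x^2}$, $\kappa(r)=\nu r+r^2$ and $\zeta=(a-\tilde a)\,\phi_1^\lambda*\xi$. Define
\[
w(t)=\int_0^tP_{\kappa(t-r)}\,d(B-\tilde B)(r),\qquad m(t)=\int_0^t2(t-r)\,\partial_xP_{\kappa(t-r)}\zeta(r)\,dr .
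\]
Then $w_t=\nu w_{xx}+\partial_t(B-\tilde B)+m$. So $\tilde h+w$ solves the equation of $h$ with an extra source bounded by $|m|+C_F|w_x|$.

The kernels of $P_\kappa$ and $\partial_xP_\kappa$ have squared $L^2$ norms $C\kappa^{-1/2}$ and $C\kappa^{-3/2}$, and $r^2\le\kappa(r)$. Hence, for $t\le1$, the variances of $w_x$ and $m$ at $(t,x)$ are at most
\[
C\delta^2(1+|x|)^2\int_0^1\kappa(r)^{-1/2}dr\le C\delta^2(1+|x|)^2(1+\log\lambda).
\]
As for the stochastic heat equation, their increments between points $z,z'$ of a unit square have variance at most $C\delta^2(1+|x|)^2\lambda^C|z-z'|^{1/2}$. We apply (G1) in each unit square and take a union bound. This gives
\[
|m|+|w_x|\le\delta(1+\log\lambda)K(1+x^2)\quad\text{on }[0,1]\times\RR,
\]
with $K$ as in the statement. On $[0,1]^2$, (G1) gives the same bound for $w$ and $B-\tilde B$. Lemma \ref{lem:FK} completes the proof.

\subsection{Proof of Lemma \ref{lem:flow}}\label{app:flow}

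By comparison, a uniformly continuous classical solution $\Psi$ of (\ref{eq:flow}) up to an error $e$ satisfies
\begin{equation}\label{eq:approx}
\|\Psi(s,\cdot)-F_s\|_\infty\le\|\Psi(0,\cdot)-F\|_\infty+es .
\end{equation}
Let $F^r$ be a mollification of $F$ at scale $r$. Then $|F^r-F|\le Cr$ and $|(F^r)''|\le C/r$.

1. Comparison with translates gives the Lipschitz bound. Taking $\Psi=F^r$ and $r=s^{3/4}$ in (\ref{eq:approx}) gives $\|F_s-F\|_\infty\le Cs^{3/4}$. The general case follows from the semigroup property.

2. Let $\theta(v)=\alpha v(v^2+\delta^6)^{-1/3}$. This function is smooth, $\theta'>0$, and $|\theta(v)-\alpha v^{1/3}|\le C\delta$. Consider
\[
\partial_sv=(\theta'(v)v_p)_p,\qquad v(0,\cdot)=(F^\delta)'' .
\]
This equation is uniformly parabolic on the range of its datum. By \cite[Chap.~V, Theorem 8.1]{LSU} it has a classical solution, with $v,v_p,v_{pp},\partial_sv$ bounded in terms of $s_0,\delta,C_F$. Set $\Psi=F^\delta+\int_0^s\theta(v)$. Then $\Psi_{pp}=v$ and $\partial_s\Psi=\theta(\Psi_{pp})$. Comparison with translates gives $|\Psi_p|\le C_F$, and (\ref{eq:approx}) gives the remaining bound.

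3. Let $k$ be smooth with bounded derivatives, such that $|k-\alpha(F'')^{1/3}|\le\delta$. Up to time $s$, the function $F+sk$ solves (\ref{eq:flow}) with an error $\delta+C_\delta s^{1/3}$. Apply (\ref{eq:approx}), then let $s\to0$ and $\delta\to0$.

4. The function $\Psi$ of part 2 is periodic. Let $y=\int\Psi_p^2$ over a period. By the inequalities of Young and Poincar\'e,
\[
y'=-2\int v\,\theta(v)\le-\alpha\int|v|^{4/3}+C\delta^4\le-cy^{2/3}+C\delta^4 ,
\]
with constants depending on the period. So $y\le C\delta^6$ after a time that does not depend on $\delta$. Let $\delta\to0$.

\section{Proofs in Section \ref{sec:shock}}

\subsection{Proof of Theorem \ref{thm:shock}}\label{app:shock}

We work at scale $T$. Let $h^\pm$ be the solutions with data $u_\pm x$. The difference $z$ of two solutions of the conservation law solves $z_t+(bz)_x=\nu z_{xx}$ with $b$ bounded. Hence $u^+\le u\le u^-$ and $u^+<u^-$. By Lemma \ref{lem:FK}, the function $h^--h^+-(u_--u_+)x$ is bounded. So $(h^--h^+)(1,\cdot)$ is an increasing bijection of $\RR$.

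By the assumption on $U$, we can normalize the primitive $h$ of $u$ so that initially $h^\mp-h\to0$ as $x\to\mp\infty$. By Lemma \ref{lem:FK} this remains true at time one. The two sides of (\ref{eq:center}) at time $T$ are therefore $T(h^--h)$ and $T(h^+-h)$, evaluated at $(1,\mathcal C(T)/T)$. Thus $\mathcal C(T)/T$ is the unique zero of $(h^--h^+)(1,\cdot)$.

The field $h^--h^+-(u_--u_+)x$ is stationary in $x$. Hence
\[
\PP\big(\mathcal C(T)/T\le v\big)=\PP\big((h^--h^+)(1,v)\ge0\big)=\PP\big((h^+-h^-)(1,0)\le(u_--u_+)v\big),
\]
that is,
\begin{equation}\label{eq:law}
\frac{\mathcal C(T)}T\overset{\rm law}=\frac{h^+(1,0)-h^-(1,0)}{u_--u_+}.
\end{equation}
The LDP follows from Theorem \ref{thm:main} and the contraction principle. The infimum in $\mathcal J_s$ is attained when it is finite. So the only zero corresponds to $f=0$, and $\cH^\pm_s[0](1,0)=-F_s(u_\pm)$.

To prove (\ref{eq:quad}), first let $f$ be smooth and set $\Phi=\int_0^xf$. The function $(\cH_s^\pm[\delta f]-\cH_s^\pm[0])/\delta$ has zero datum, source $\Phi$ and Hamiltonian $(F_s(u_\pm+\delta z)-F_s(u_\pm))/\delta$. As $\delta\to0$ this Hamiltonian tends locally uniformly to $F_s'(u_\pm)z$. By stability of viscosity solutions, the value at $(1,0)$ tends to
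\[
\int_0^1\Phi\big(t,-(1-t)F_s'(u_\pm)\big)\,dt .
\]
These quotients are $1$-Lipschitz in $f$ for $|\cdot|_1$, so the convergence is uniform on $L^2$ balls. Therefore
\[
\cH_s^+[f](1,0)-\cH_s^-[f](1,0)=(u_--u_+)\gamma_s\pm\iint_\triangle f+o(\|f\|_{L^2}).
\]
Here $\triangle$ is the triangle between the two backward characteristics. Its area is $|F_s'(u_-)-F_s'(u_+)|/2$, and the sign is that of $F_s'(u_-)-F_s'(u_+)$. Multiples of $1_\triangle$ and the intermediate value theorem give the upper bound in (\ref{eq:quad}). The Cauchy--Schwarz inequality gives the lower bound.

\subsection{Proof of Theorem \ref{thm:fixed}}\label{app:fixed}

Let $h^p$ be the solution at scale $T$ with datum $\ell_p$. Set $M=(\log T)^{3/4}$ and $\Lambda_T(p)=-h^{Mp}(1,0)/M$. The function $h^{Mp}/M$ solves (\ref{eq:h}) with the $C_F$-Lipschitz flux $F^{(M)}=F(M\,\cdot)/M$ and the amplitude $\eps/M$. This amplitude tends to zero, while $(\eps/M)^{4/3}\log T=\eps^{4/3}=:s$. By (\ref{eq:affine}), $\Lambda_T(p)-F^{(M)}_s(p)\to0$ in probability.

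Let $\bar c=(c_++c_-)/2$ and $k=(c_+-c_-)/2$. Then $F^{(M)}(p)\to\bar cp+k|p|$ locally uniformly. By Lemma \ref{lem:flow} and the stability and uniqueness of viscosity solutions, $F^{(M)}_s$ converges to the solution of (\ref{eq:flow}) with this datum. Direct differentiation shows that this solution is
\[
\Lambda(p)=\bar cp+\sqrt{k^2p^2+k\,(4\alpha s/3)^{3/2}} .
\]
It is smooth, and $\Lambda'(0)=\bar c$.

Since $F$ is convex, $(h^p+h^{p'})/2$ solves (\ref{eq:h}) with a nonpositive source. By Lemma \ref{lem:FK} it lies below $h^{(p+p')/2}$, so $\Lambda_T$ is convex. By (\ref{eq:law}), $\mathcal C(T)/T$ has the law of the difference quotient of $\Lambda_T$ over $[u_+/M,u_-/M]$. For large $T$ this quotient lies between those over $[-2\delta,-\delta]$ and $[\delta,2\delta]$. Let $T\to\infty$ and then $\delta\to0$.

\section{Proofs in Section \ref{sec:ren}}\label{app:C}

\subsection{Proof of Lemma \ref{lem:scheme}}

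For a dyadic interval $J\subset[0,1]$, let $B_J(x)$ be the increment of $B(\cdot,x)$ over $J$. Consider the event that, for all $J$ with $|J|\ge\tau$ and all integers $m$, the oscillation of $B_J$ on $[m|J|,(m+1)|J|]$ is at most $\eps L|J|(1+|m||J|)$. By (G1) and a union bound, it has high probability. On this event
\begin{equation}\label{eq:rect}
|B_J(x)-B_J(y)|\le C\eps L(1+|x|+|y|)(|J|+|x-y|).
\end{equation}

Take a sequence $x_0,\dots,x_j=x$ and set $V=1+|x|+\sum_{i\le j}|x_i-x_{i-1}|$. Then $V^2\le C(1+x^2+\cE)$. Extend the sequence by zeros up to the index $1/\tau$. This does not change $\sum_iB_i(x_i)$, because $B_i(0)=0$. Let $x_J$ be the value of the sequence at the right endpoint of $J$, and let $J'$ be the left half of $J$. Telescoping over dyadic generations gives
\[
\sum_iB_i(x_i)=B_{[0,1]}(x_{[0,1]})+\sum_{|J|>\tau}\big[B_{J'}(x_{J'})-B_{J'}(x_J)\big].
\]
There are at most $CL$ generations. By (\ref{eq:rect}) each of them, and also the first term, contributes at most $C\eps LV^2$. Thus
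\begin{equation}\label{eq:disc}
\sum_{i\le j}\big[B_i(x_i)+\tau\delta(1+|x_i|)\big]\le C(\delta+\eps L^2)(1+x^2+\cE).
\end{equation}

Now fix $(t_i,x)$. Let $(e,p)$ be a limit of gradients of $g$, taken at points that tend to $(t_i,x)$ and at which the supersolution conditions hold. Then $p\in\cI$ and $e+G(t_i,x,p)\ge0$. By semiconcavity, for all $y$,
\[
g(t_{i-1},y)\le g(t_i,x)-\tau e+p(y-x)+\frac{\tau^2+|y-x|^2}{2r}.
\]
We compare with this affine datum by Lemma \ref{lem:FK} and use (\ref{eq:cons}). This gives
\[
S_i[g(t_{i-1},\cdot)](x)\le g(t_i,x)+B_i(x)+\tau\delta(1+|x|)+C\tau^2/r .
\]
The claim follows from (\ref{eq:disc}) and Lemma \ref{lem:iter} with $\mu=C(\delta+\eps L^2)$.

\subsection{Proof of Lemma \ref{lem:infconv}}

For $z=(t,x)$ let
\[
\bar h_r(z)=\min_{z'\in[0,2]\times\RR}\Big[\bar h(z')+\frac{|z-z'|^2}{2r}\Big].
\]
The function $\bar h_r-|z|^2/(2r)$ is concave. The minimizer $z'$ lies within a distance $\varrho=O(\sqrt r)$ of $z$. So $\bar h_r$ is Lipschitz, and it tends uniformly to $\bar h$ as $r\to0$. At a point of differentiability with $\varrho<t<2-\varrho$, the gradient of $\bar h_r$ is a subgradient of $\bar h$ at $z'$. Hence $\partial_t\bar h_r+G(z',\partial_x\bar h_r)\ge0$ there.

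For part 1, take $g(t,x)=\bar h_r(t+\varrho,x)+\omega(1+t)/3$ with $r$ small. In part 2 we can take $\varrho=Cr$, and we have $|\bar h_r-\bar h|\le Cr$ and $\partial_x\bar h_r\in\cI$. Take $g(t,x)=\bar h_r(t+\varrho,x)+Cr$.

\subsection{Proof of Lemma \ref{lem:burgers}}\label{app:burgers}

Let $k_1=0$ and $k_{i+1}=\cQ(k_i+\eps W_i)$. We first show that the following hold with high probability.
\begin{itemize}
\item[(a)] For $2\le i\le N$ and $|x|\le N^3$, every optimal point $y$ in the definition of $k_i(x)$ satisfies $|y-x|\le C\eps^{2/15}$. Consequently $k_i$ is $C\eps^{2/15}$-Lipschitz on $[-N^3,N^3]$.
\item[(b)] $k_N(x)=-N\sigma(\alpha q^{1/3}+o(1))$, uniformly for $|x|\le N$.
\end{itemize}
Changing the signs of $k_i$, $W_i$ and $q$, we may assume $q>0$ for these two claims. We measure lengths in units of $(\eps q)^{2/3}$ and $k_i$ in units of $\eps^{4/3}q^{1/3}$. By Brownian scaling, $k_i(x)$ is then the minimum of the functional in (\ref{eq:A}) over paths with $i$ steps, with $x_i=x$ and $x_0$ free. The range in (a) is contained in $|x|\le N^4$.

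\emph{Proof of (a).} With high probability $|W_j(y)|\le N+|y|$ for all $j\le N$ and all $y$. Then minimizers exist. Comparing a minimizer with the constant path shows that $R=\max_j|x_j-x|$ satisfies $R^2\le2N^2(2N+2|x|+R)$. So minimizers stay in $[-2N^4,2N^4]$.

Apply (K2) to all integer time intervals in $[0,N]$ whose length $2^m$ is at least $2$, and to all pairs of intervals of length $2^m$ from a cover of $[-2N^4,2N^4]$. There are at most $N^C$ cases. With high probability, all the midpoint deviations are therefore at most $Cn^{1/3}2^m$. So the mean slope of a minimizer over such a time interval differs by at most $Cn^{1/3}$ from its mean slope over either half. It follows that any two increments within such an interval differ by at most $Cn^{4/3}$.

The interval $[0,i]$ is covered by two such intervals that share a step. The first increment vanishes, because $x_0$ is free. Hence all increments are at most $Cn^{4/3}$, which is at most $C\eps^{2/15}$ in the original units. In those units $k_i$ is semiconcave, with derivative $(x-y)/q$ almost everywhere. This proves (a).

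\emph{Proof of (b).} In the new units $k_N(x)=\min_yA_N(y,x)$. By the bound on the increments, both $x$ and the optimal $y$ lie in $[-R_0,R_0]$, where $R_0=CN\eps^{-2/3}$. Let $Z(y,x)$ be the sum of $W_1,\dots,W_{N-1}$ along the straight line from $y$ to $x$. Subtracting this line from the path shows that
\[
A_N(y,x)=\frac{(x-y)^2}{2N}+Z(y,x)+A'(y,x),
\]
where $A'(y,x)$ has the law of $A_N(0,0)$. By (G1), with high probability
\[
|Z|\le L\sqrt{NR_0}=o(Nn)\quad\text{on }[-2R_0,2R_0]^2 .
\]
By (K3) and a union bound, with high probability $|A'-\EE A_N(0,0)|\le CNn^{2/3}$ at all integer points of this square.

Rounding the two endpoints of a minimizer to integers changes its energy by at most $Cn^{4/3}$. This gives $k_N(x)\ge\EE A_N(0,0)-o(Nn)$. The opposite bound follows from $k_N(x)\le A_N(\lfloor x\rfloor,\lfloor x\rfloor)+Cn^{4/3}$. Now (K1) gives (b).

\emph{Construction of $g_i$.} We return to the original units and to $q$ of either sign. With high probability $|W_i(x)|\le N+|x|$ for all $i\le N$ and all $x$. Also, each $W_i$ oscillates by at most $\eps^{1/4}$ on every interval $[j\eps,(j+1)\eps]$ that meets $[-N^3,N^3]$, except with probability $CN^4\eps^{-1}\exp(-c\eps^{-1/2})\to0$. Let $\hat W_i$ be the piecewise linear interpolation of $W_i$ on $\eps\mathbb Z$, let $\pi$ be the projection onto $[-N^3,N^3]$, and set
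\[
g_i=(k_i+\eps\hat W_i)\circ\pi,\qquad1\le i\le N .
\]
By (a), the Lipschitz constant of $g_i$ is at most $C\eps^{2/15}+\eps^{1/4}\le\eta$. Inequality (\ref{eq:b2}) follows from (b), since $|\eps\hat W_N|\le C\eps N$ on $[0,N]$.

Let $|x|\le N^3-1$ and $i\ge2$. The optimal points for $\cQ g_{i-1}(x)$ and for $k_i(x)$ are both within distance $1$ of $x$. On that range $g_{i-1}$ and $k_{i-1}+\eps W_{i-1}$ differ by at most $\eps$. Hence $|\cQ g_{i-1}(x)-k_i(x)|\le\eps$, which is trivially true also for $i=1$. This gives (\ref{eq:b1}) for such $x$.

For larger $|x|$, compare with the nearer of the two points $\pm(N^3-1)$. The functions $\cQ g_{i-1}$ and $g_i$ are $1$-Lipschitz, and $|W_i(x)|\le N+|x|$. So the additional error is at most $C|x|\le Cx^2/N^3$, and (\ref{eq:b1}) holds on all of $\RR$.

\end{document}
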